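\documentclass[reqno]{amsart}
\usepackage[left=3cm, right=3cm, bottom=3.5cm]{geometry}
\usepackage{amssymb,hyperref}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Gradient bounds for heat flow and Poisson maximal functions]{Gradient bounds of optimal order for the heat flow and Poisson maximal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B25, 46E35, 26B30, 35K08}
\keywords{Maximal operators, Sobolev spaces, bounded variation, heat kernel, Poisson kernel, high dimensions}

\begin{document}

\begin{abstract}
We prove the endpoint gradient bound for the heat flow and Poisson maximal operators on $\R^d$ with no symmetry assumption, and we find the order of growth of the best constants. If $u_0\in W^{1,1}(\R^d)$, then the maximal function $u^*$ is weakly differentiable and
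$$\|\nabla u^*\|_{L^1(\R^d)}\le C\,\Lambda_d\,\|\nabla u_0\|_{L^1(\R^d)},$$
where $C$ is absolute, $\Lambda_d=\sqrt d$ for the heat kernel and $\Lambda_d=\log(2d)$ for the Poisson kernel. Both rates are optimal. Carneiro and Gonz\'alez-Riquelme had obtained this inequality for radial data, with an unspecified dimensional constant.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical background}
Kinnunen \cite{Ki} showed that the Hardy--Littlewood maximal operator $M$ is bounded on $W^{1,p}(\R^d)$ for $p>1$. Haj\l asz and Onninen \cite{HO} asked whether $\|\nabla Mf\|_1\le C_d\|\nabla f\|_1$ for $f\in W^{1,1}(\R^d)$. On the line this was proved in \cite{Ta, AP} for the uncentered operator and in \cite{Ku} for the centered one. In higher dimensions, Luiro \cite{Lu} treated uncentered balls and radial data, and Weigt \cite{We} treated uncentered cubes. Very recently, a preprint of OpenAI \cite{OA} settled the case of centered disks in the plane, and Long \cite{Lo} extended the method to centered balls and $C^{1,\theta}$ convex bodies in all dimensions. That method is set up for compactly supported kernels, and the growth of the constants with $d$ is not tracked.

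Carneiro and Weigt \cite{CW} conjecture such a bound for every radial decreasing kernel, with a constant depending only on $d$, and they raise the question of its growth. They show that $\sqrt d\log d$ is the right order for $M$ when the datum is a radial characteristic function or is radial decreasing.

\subsection{Maximal operators of convolution type}
We work with the kernels $\varphi_{a,b}$ associated in \cite{CFS, CGR} with the equation $au_{tt}-bu_t+\Delta u=0$ in $\R^d\times(0,\infty)$:
\begin{align}
\varphi_{1,0}(x,t)&=\frac{\Gamma(\frac{d+1}{2})}{\pi^{(d+1)/2}}\,\frac{t}{(|x|^2+t^2)^{(d+1)/2}} &&\text{(Poisson kernel)},\label{K1}\\
\varphi_{0,1}(x,t)&=(4\pi t)^{-d/2}e^{-|x|^2/4t}&&\text{(heat kernel)},\label{K2}\\
\varphi_{1,1}(x,t)&=\int_{\R^d}e^{-\frac t2\left(\sqrt{1+16\pi^2|\xi|^2}-1\right)}e^{2\pi i x\cdot\xi}\,\d\xi.\label{K3}
\end{align}
Given one of these kernels $\varphi$ and a datum $u_0$, set
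$$u^*(x)=\sup_{t>0}\big(|u_0|*\varphi(\cdot,t)\big)(x).$$
For $d=1$ the endpoint gradient bound holds with constant one \cite{CS, CFS}. For $d\ge2$, Carneiro and Gonz\'alez-Riquelme \cite[Theorem 1]{CGR} proved it for radial $u_0$, with a constant depending on $d$. We remove the symmetry assumption and determine the order of the constant. Put
$$\Lambda_d=\begin{cases}\log(2d)&\text{for the kernel \eqref{K1}},\\ \sqrt d&\text{for the kernels \eqref{K2} and \eqref{K3}}.\end{cases}$$

\begin{theorem}\label{Thm1}
There is an absolute constant $C$ with the following property. Let $d\ge1$ and let $\varphi$ be one of \eqref{K1}--\eqref{K3}. For every $u_0\in W^{1,1}(\R^d)$, the function $u^*$ is weakly differentiable and
$$\|\nabla u^*\|_{L^1(\R^d)}\le C\,\Lambda_d\,\|\nabla u_0\|_{L^1(\R^d)}.$$
For every $u_0\in L^1(\R^d)$ of bounded variation, $u^*$ is locally integrable and $\Var(u^*)\le C\Lambda_d\Var(u_0)$.
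\end{theorem}

The rate $\Lambda_d$ cannot be lowered, even for the data considered in \cite{CGR}.

\begin{theorem}\label{Thm2}
There is an absolute constant $c>0$ such that, for each $d\ge1$ and each of the three kernels, some nonzero radial $u_0\in W^{1,1}(\R^d)$ satisfies
$$\|\nabla u^*\|_{L^1(\R^d)}\ge c\,\Lambda_d\,\|\nabla u_0\|_{L^1(\R^d)}.$$
\end{theorem}

We know of no earlier proof of Theorem \ref{Thm1} for $d\ge2$, even with an arbitrary dimensional constant. We do not compute the exact best constants, and we do not treat the spherical operators of \cite{CGR} or the general kernels of \cite{CW}.

Here is the idea of the proof. If $\nabla u^*$ stayed close in direction to a fixed vector $X$, then $|\nabla u^*|$ would be comparable to $X\cdot\nabla u^*$, which can be integrated by parts. We therefore cut the time axis at random into pieces on which the gradient of the evolution has an almost constant direction. The cuts are paid for by the decrease in time of the $L^1$-norm of this gradient. We choose the directions about $\log d$ dyadic scales before they are used, which absorbs all errors that are polynomial in $d$. This delay costs a factor $\log d$. For the heat kernel a single scale may already cost $\sqrt d$, and we use the fact that gradients are curl-free to show that the two costs add rather than multiply.

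The broad plan of proving a signed estimate on a finite band of scales, by means of a random history of directions, is shared with \cite{OA, Lo}, although no result of those papers is used. Our choice of directions is in the spirit of $\varepsilon$-approximability \cite{Va, HR}, and the fields in Section \ref{S3} are suggested by Rota's martingale representation \cite{Ro}. As in \cite{CW}, the lower bounds come from the unit ball.

\subsection{Notation}
The symbols $\lesssim$, $\gtrsim$ and $\simeq$ involve \emph{absolute} constants only. Vectors carry the Euclidean norm and matrices the Hilbert--Schmidt norm, while $\nabla$ and $\dv$ act in $x$. We write $\varphi_t=\varphi(\cdot,t)$ and $S_tg=\varphi_t*g$, with $S_0$ the identity. The symbol $H_t$ denotes both the heat kernel and convolution with it. We set $t_k=2^k$ and $I_k=[t_{k-1},t_k]$. Finally, $m$ is the integer with
$$c_0d^3\le 2^m<2c_0d^3,$$
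where $c_0\ge1600$ is a sufficiently large absolute constant. Thus $m\simeq\log(2d)$.

\section{Proof of Theorem \ref{Thm1}: preliminaries}

\subsection{Setup}
Until \S\ref{General}, we fix a real-valued $f\in C_c^\infty(\R^d)$ with $\|\nabla f\|_1=1$ and put $u(\cdot,t)=S_tf$. Our goal is to show that, for all integers $p<q$,
\begin{equation}\label{band}
\Big\|\nabla\max_{t_p\le t\le t_q}u(\cdot,t)\Big\|_1\lesssim\Lambda_d.
\end{equation}
The $\varphi_t$ are even probability densities and form a convolution semigroup. Write $F(t)=\nabla u(\cdot,t)$ and $F_k=F(t_k)$. For $s\le t$ define
$$\delta(s,t)=S_{t-s}|F(s)|-|F(t)|.$$
This function is nonnegative and pointwise non-increasing in $s$. Its integral is $\|F(s)\|_1-\|F(t)\|_1$, so that
\begin{equation}\label{tel}
\sum_{k\in\mathbb Z}\|\delta(t_{k-n},t_k)\|_1\le n\qquad(n\ge0).
\end{equation}
For $0<\alpha<1$ and $X,\xi\in\R^d$ let
$$\psi_\alpha(X,\xi)=(\alpha|\xi|-X\cdot\xi)_+.$$
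This is convex in $X$, convex and subadditive in $\xi$, and non-decreasing in $\alpha$. It is at most $2|\xi|$ when $|X|\le1$.

\subsection{Cutting the time axis}

\begin{lemma}\label{Lcut}
Let $v\in C^1(\R^d\times[t_p,t_q])$ be real-valued, with $\max_t(|v|+|\nabla v|)\in L^1\cap L^\infty$. For $p<k\le q$ let $X_k$ be a Lipschitz vector field with $|X_k|\le1$. Let $r_p,\dots,r_q:\R^d\to[0,1]$ be Lipschitz functions with $r_p=r_q=1$ and
$$r_k\ge\min\{1,4|X_{k+1}-X_k|\}\qquad(p<k<q).$$
Let $\mathcal C_k$ be the set of $x$ for which $\partial_tv(x,\cdot)$ has a zero in $I_k$, and let $\omega_k=\max_{t_p\le t\le t_k}v(\cdot,t)-v(\cdot,t_k)$. Then
$$\Big\|\nabla\max_{t_p\le t\le t_q}v(\cdot,t)\Big\|_1\lesssim[I]+[II]+[III],$$
where
\begin{gather*}
[I]=\sum_{k=p+1}^q\int_{\mathcal C_k}\max_{t\in I_k}\psi_{1/2}\big(X_k,\nabla v(\cdot,t)\big),\qquad
[II]=\sum_{k=p}^q\int r_k\,|\nabla v(\cdot,t_k)|,\\
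[III]=\sum_{k=p+1}^q\int\big(r_k|\dv X_k|+|\nabla r_k|\big)\,\omega_k.
\end{gather*}
\end{lemma}

\begin{proof}
For $p\le i<j\le q$ let $M_{ij}=\max_{t_i\le t\le t_j}v(\cdot,t)$, and let $v_k=M_{k-1,k}$. We work at a point $x$ where all the Lipschitz functions involved are differentiable. If two such functions are ordered and agree at $x$, their gradients agree at $x$. In particular, $\nabla v_k(x)=\nabla v(x,t)$ for each maximizing $t\in I_k$.

Cut at each $t_k$, independently, with probability $r_k(x)$. Call the intervals between consecutive cuts \emph{pieces}. The probability that $[t_i,t_j]$ is a piece equals $\pi_{ij}=r_ir_j\prod_{i<l<j}(1-r_l)$, and $\sum_i\pi_{ij}=r_j$. We bound
$$\Theta=\sum_{i<j}\pi_{ij}\,X_j\cdot\nabla M_{ij}$$
from above on average and from below pointwise.

\smallskip
\noindent\emph{Step 1: Upper bound.} The vector field $V=\sum_{i<j}\pi_{ij}(M_{ij}-v(\cdot,t_j))X_j$ belongs to $W^{1,1}$, and
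$$\dv V=\Theta-\sum_jr_jX_j\cdot\nabla v(\cdot,t_j)+\sum_{i<j}\pi_{ij}\big(M_{ij}-v(\cdot,t_j)\big)\dv X_j+\sum_{p<l<q}\nabla r_l\cdot V_l,$$
where $V_l$ is the derivative of $V$ with respect to the parameter $r_l$. Now $V$ is the expectation of a sum over pieces, so $V_l$ is the expected change in that sum when the cut at $t_l$ is switched from off to on. If this cut splits $[t_i,t_j]$, the change is
$$\big(M_{il}-v(\cdot,t_l)\big)X_l-\big(M_{ij}-M_{lj}\big)X_j.$$
Since $0\le M_{ij}-M_{lj}\le M_{il}-v(\cdot,t_l)\le\omega_l$, we have $|V_l|\le2\omega_l$. From $\int\dv V=0$ we obtain $\int\Theta\le[II]+2[III]$.

\smallskip
\noindent\emph{Step 2: Lower bound.} Fix $k$ and let $[t_i,t_j]$ be the random piece containing $I_k$. The indices $i$ and $j$ are independent. Let $\Omega_k$ be the event that $k$ is the least index in $(i,j]$ with $v_k(x)=M_{ij}(x)$. It has the form $\{i\ge i_0\}\cap\{j\le j_0\}$.

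The sum $\Sigma=\sum_{k\le l<j}r_l$ is a non-decreasing function of $j$, and
$$\E\,\Sigma=\sum_{l\ge k}r_l\,\PP(j>l)\le\sum_{l\ge k}\PP(j=l)=1.$$
Conditioning on $j\le j_0$ cannot increase its mean, so $\E[\Sigma\chi_{\Omega_k}]\le\PP(\Omega_k)$. Almost surely $r_l<1$ for $k\le l<j$, and hence $|X_j-X_k|\le\Sigma/4$. Therefore
\begin{align*}
\Theta=\sum_k\E[\chi_{\Omega_k}X_j]\cdot\nabla v_k
&\ge\sum_k\PP(\Omega_k)\big(X_k\cdot\nabla v_k-\tfrac14|\nabla v_k|\big)\\
&\ge\tfrac14|\nabla M_{pq}|-\sum_k\PP(\Omega_k)\,\psi_{1/2}(X_k,\nabla v_k).
\end{align*}
In the last step we used that $\PP(\Omega_k)=1$ for the least $k$ with $v_k(x)=M_{pq}(x)$.

If $x\in\mathcal C_k$, the $k$-th error term is at most the integrand in $[I]$. Otherwise $\partial_tv(x,\cdot)$ has a strict sign on $I_k$. If the sign is positive, then $\nabla v_k(x)=\nabla v(x,t_k)$ and $\Omega_k$ forces a cut at $t_k$, so the error is at most $2r_k|\nabla v(x,t_k)|$. If it is negative, the same holds with $k-1$ in place of $k$. Thus $\frac14\|\nabla M_{pq}\|_1\le\int\Theta+[I]+2[II]$.
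\end{proof}

\subsection{Choosing the directions}

\begin{lemma}\label{Ldir}
Let $N\in\mathbb Z$ and let $A_k\subset\R^d$, for $k\le N$, be measurable. There are sets $B_k\subset A_k$ and vector fields $Y_k,Z_k$ with the following properties, where we put $B_k=\emptyset$ and $Y_k=Z_k=0$ for $k>N$.
\begin{itemize}
\item[(i)] $|Y_k|\le1$, $|Z_k|\le2\chi_{B_k}$ and $Y_k=S_{t_k}Y_{k+1}+Z_k=\sum_{i\ge k}S_{t_i-t_k}Z_i$.
\item[(ii)] For each integer $n\ge0$,
$$\sum_i\int_{B_i}S_{t_i-t_{i-n}}|F_{i-n}|\le200+n.$$
\item[(iii)] For $k\le N$, $z\in A_k$ and $0<s<t_k$,
$$\int\varphi_{t_k-s}(z-y)\,\psi_{9/10}\big(Y_k(z),\nabla u(y,s)\big)\,\d y\le2\,\delta(s,t_k)(z).$$
\end{itemize}
\end{lemma}

\begin{proof}
We argue by downward induction. Given $Y_{k+1}$, let $\widetilde Y_k=S_{t_k}Y_{k+1}$ and
$$B_k=\big\{x\in A_k:\ \widetilde Y_k\cdot F_k<\tfrac{199}{200}|F_k|\big\}.$$
Set $Y_k=F_k/|F_k|$ on $B_k$ and $Y_k=\widetilde Y_k$ elsewhere, and let $Z_k=Y_k-\widetilde Y_k$. Since $t_{k+1}-t_k=t_k$, this gives (i). Moreover,
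$$\int Y_k\cdot F_k\ge\int\widetilde Y_k\cdot F_k+\frac1{200}\int_{B_k}|F_k|=\int Y_{k+1}\cdot F_{k+1}+\frac1{200}\int_{B_k}|F_k|.$$
The left-hand side is at most $1$, so $\sum_k\int_{B_k}|F_k|\le200$. Together with \eqref{tel}, this is (ii).

If $F_k(z)=0$, then (iii) follows from $\psi_{9/10}(Y_k(z),\xi)\le2|\xi|$. Otherwise let $e=F_k(z)/|F_k(z)|$. We have $Y_k(z)\cdot e\ge\frac{199}{200}$, hence $|Y_k(z)-e|\le\frac1{10}$ and $\psi_{9/10}(Y_k(z),\xi)\le|\xi|-e\cdot\xi$. With $\xi=\nabla u(y,s)$, the last expression integrates against $\varphi_{t_k-s}(z-y)$ to exactly $\delta(s,t_k)(z)$.
\end{proof}

\section{Proof of Theorem \ref{Thm1}: the Poisson kernel}\label{S3}

In this section $\varphi=\varphi_{1,b}$ with $b\in\{0,1\}$, so that we also cover \eqref{K3} for small times.

\begin{proposition}\label{Pell}
If $p<q\le0$, the left-hand side of \eqref{band} is $\lesssim\log(2d)$.
\end{proposition}

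For the Poisson kernel a dilation removes the restriction $q\le0$, and \eqref{band} follows.

\subsection{Kernel estimates}
The classical subordination formula for $e^{-t\sqrt\lambda}$, taken at $\lambda=b^2/4+4\pi^2|\xi|^2$, gives
\begin{equation}\label{sub}
\varphi_t=\int_0^\infty H_s\,\mu_t(s)\,\d s,\qquad\mu_t(s)=\frac{t}{\sqrt{4\pi}\,s^{3/2}}\,e^{-(t-bs)^2/4s},
\end{equation}
where $\mu_t$ is a probability density.

\begin{lemma}
Let $0<t'\le t\le4$, and let $g\in C^1(\R^d)$ have bounded gradient. Then
\begin{gather}
\varphi_t\lesssim(t/t')\,\varphi_{t'},\label{E1}\\
|\nabla\varphi_t|+|\partial_t\varphi_t|\lesssim(d/t)\,\varphi_t,\label{E2}\\
\int|\nabla\varphi_t(y)|\,|g(z+y)-g(z)|\,\d y\lesssim d\sup_{0<\sigma\le t}S_\sigma|\nabla g|(z).\label{E3}
\end{gather}
\end{lemma}

\begin{proof}
Inequality \eqref{E1} already holds for $\mu_t$. Next, $\varphi_t(x)$ is a constant multiple of $te^{bt/2}\Phi(\rho)$, where
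$$\rho=\sqrt{t^2+|x|^2},\qquad\Phi(\rho)=\int_0^\infty s^{-(d+3)/2}e^{-\rho^2/4s-b^2s/4}\,\d s.$$
Let $\langle\cdot\rangle$ denote the mean with respect to the normalized integrand. The $s$-derivative of the integrand has integral zero, so $\frac{\rho^2}4\langle s^{-2}\rangle=\frac{d+3}2\langle s^{-1}\rangle+\frac{b^2}4$. By Cauchy--Schwarz, $\kappa=-\Phi'/\Phi=\frac\rho2\langle s^{-1}\rangle$ satisfies $\kappa^2\le\frac{d+3}\rho\kappa+\frac{b^2}4$. Hence $0\le\kappa\le\frac{d+3}\rho+\frac b2$, which yields \eqref{E2}.

For \eqref{E3}, bound $|g(z+y)-g(z)|$ by the integral of $|\nabla g|$ along the segment. Since $\varphi_t$ is radial decreasing, an integration by parts in $|y|$ bounds the left-hand side by
$$\int\varphi_t(y)\,|\nabla g(z+y)|\,\d y+(d-1)\int_0^1\!\!\int\varphi_t(y)\,|\nabla g(z+\theta y)|\,\d y\,\d\theta.$$
Finally, $\theta^{-2}\mu_t(s/\theta^2)\le e^{bt/2}\mu_{\theta t}(s)$ for $0<\theta\le1$, and so $\theta^{-d}\varphi_t(y/\theta)\lesssim\varphi_{\theta t}(y)$.
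\end{proof}

\subsection{Proof of Proposition \ref{Pell}}
Apply Lemma \ref{Ldir} with $N=0$ and
$$A_k=\{x:\ \partial_tu(x,t)=0\text{ for some }t\in[t_k,t_{k+1}]\}.$$
We then use Lemma \ref{Lcut} with $v=u$, so that $\mathcal C_k=A_{k-1}$, and with
$$X_k=S_{t_{k+m}}Y_{k+m}=\sum_{i\ge k+m}S_{t_i}Z_i,\qquad r_k=\min\{1,8S_{t_{k+m}}\chi_{B_{k+m}}\}\quad(p<k<q).$$
These choices are admissible because $X_k-X_{k+1}=S_{t_{k+m}}Z_{k+m}$.

\subsubsection*{Step 1: The term $[I]$}
Fix $k$, and put $l=k-1$ and $n=k+m$. For $j\le n$ let $Q_j=|Y_j-S_{t_n-t_j}Y_n|$. Then $Q_n=0$, $Q_j\le2$, and $Q_j\le2\chi_{B_j}+S_{t_j}Q_{j+1}$ for $j<n$. Multiply the last inequality by $|F_j|$, integrate, and use $S_{t_j}|F_j|=|F_{j+1}|+\delta(t_j,t_{j+1})$. Iterating, we get
\begin{equation}\label{Q}
\int Q_l\,|F_l|\le2\sum_{j=l}^{n-1}\Big(\int_{B_j}|F_j|+\|\delta(t_j,t_{j+1})\|_1\Big).
\end{equation}
If $n\le0$, then \eqref{E2} gives $|X_k-S_{t_n-t_l}Y_n|\lesssim d\,2^{-m}$. If $n>0$, both fields vanish. With $c_0$ large we thus have $|X_k-Y_l|\le\frac25+Q_l$, and so
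$$\psi_{1/2}(X_k,\xi)\le\psi_{9/10}(Y_l,\xi)+Q_l|\xi|.$$
Let $x\in A_l$ and $t\in I_k$. We write $F(t)=S_{t-t_{l-1}}F_{l-1}$ and use Jensen's inequality, \eqref{E1} and Lemma \ref{Ldir}(iii):
\begin{align*}
\psi_{1/2}\big(X_k(x),\nabla u(x,t)\big)&\lesssim\int\varphi_{t_{l-1}}(x-y)\,\psi_{1/2}\big(X_k(x),F_{l-1}(y)\big)\,\d y\\
&\lesssim\delta(t_{l-1},t_l)(x)+Q_l(x)|F_l(x)|.
\end{align*}
When we sum over $k$, each index $j$ occurs in \eqref{Q} at most $m+1$ times. By \eqref{tel} and Lemma \ref{Ldir}(ii), $[I]\lesssim m$.

\subsubsection*{Step 2: The term $[II]$}
The indices $k=p,q$ contribute at most $2$. By \eqref{E1} and Lemma \ref{Ldir}(ii),
$$[II]\le2+8\sum_i\int_{B_i}S_{t_i}|F_{i-m}|\lesssim1+\sum_i\int_{B_i}S_{t_i-t_{i-m}}|F_{i-m}|\lesssim m.$$

\subsubsection*{Step 3: The term $[III]$}
For the Poisson kernel, $\|\partial_tu(\cdot,t)\|_1$ is not controlled by $\|\nabla f\|_1$. This is why we change direction only at points that have a critical time.

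Let $g=e^{-bt}\partial_tu$ and $w_j=S_{t_{j-1}}|F_{j-1}|$. The differential equation gives $\partial_tg=-e^{-bt}\dv F(t)$, while $\nabla g=e^{-bt}\partial_tF(t)$. Writing $F(t)=S_{t-t_{j-1}}F_{j-1}$ and using \eqref{E1} and \eqref{E2}, we find
\begin{equation}\label{g}
|\partial_tg(x,t)|+|\nabla g(x,t)|\lesssim\frac d{t_j}\,w_j(x)\qquad(t_j\le t\le t_{j+1},\ j\le0).
\end{equation}
Let $z\in B_i\subset A_i$. Then $g(z,\cdot)$ has a zero in $[t_i,t_{i+1}]$, so $|g(z,t_i)|\lesssim d\,w_i(z)$. Also $S_\sigma w_i\lesssim w_i$ for $\sigma\le t_i$, by \eqref{E1}. Hence \eqref{E2}, \eqref{E3} and \eqref{g} give
$$\big(|\nabla\varphi_{t_i}|*|g(\cdot,t_i)|\big)(z)\lesssim\frac{d^2}{t_i}\,w_i(z).$$
Now let $j<i$ and $s\in[t_j,t_{j+1}]$. By \eqref{g}, we have $|g(\cdot,s)-g(\cdot,t_i)|\lesssim d\sum_{j\le l<i}w_l$. For these $l$,
$$|\nabla\varphi_{t_i}|*w_l\lesssim\frac d{t_i}S_{t_i-t_{l-1}}|F_{l-1}|\le\frac d{t_i}S_{t_i-t_{j-1}}|F_{j-1}|,$$
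and likewise $w_i\le S_{t_i-t_{j-1}}|F_{j-1}|$. Altogether,
$$|\nabla\varphi_{t_i}|*|\partial_tu(\cdot,s)|\lesssim\frac{d^2}{t_i}\,(i-j)\,S_{t_i-t_{j-1}}|F_{j-1}|\qquad\text{on }B_i.$$
We combine this with
$$r_k|\dv X_k|+|\nabla r_k|\lesssim\sum_{i\ge k+m}|\nabla\varphi_{t_i}|*\chi_{B_i},\qquad\omega_k\le\sum_{j<k}\int_{t_j}^{t_{j+1}}|\partial_tu(\cdot,s)|\,\d s.$$
A pair $(i,j)$ with $i-j=n$ occurs only if $n>m$, and then for at most $n$ values of $k$. By Lemma \ref{Ldir}(ii),
$$[III]\lesssim d^2\sum_{n>m}n^2\,2^{-n}(201+n)\lesssim d^2m^32^{-m}\lesssim1.$$
This proves Proposition \ref{Pell}.\qed

\section{Proof of Theorem \ref{Thm1}: the heat kernel}

In this section $S_t=H_t$. We prove \eqref{band} in a form that allows a perturbation, which will be needed for \eqref{K3}.

\begin{proposition}\label{Pheat}
Let $h$ satisfy the hypotheses imposed on $v$ in Lemma \ref{Lcut}, and set
$$h_k=\max_{t\in I_k}\big(|\nabla h(\cdot,t)|+t_k^{-1/2}|h(\cdot,t)|\big).$$
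Then
$$\Big\|\nabla\max_{t_p\le t\le t_q}(u+h)(\cdot,t)\Big\|_1\lesssim\sqrt d+\sum_{k=p+1}^q\|h_k\|_1.$$
\end{proposition}

\subsection{Kernel estimates}
Since $\partial_tH_t=\big(\frac{|x|^2}{4t^2}-\frac d{2t}\big)H_t$, the value $H_t(x)$ increases with $t$ while $t\le|x|^2/2d$. The explicit formula for $H_t$ also gives
\begin{gather}
H_s\lesssim H_t\qquad\text{if }\big(1-\tfrac1{2d}\big)t\le s\le t,\label{H1}\\
|\nabla H_t|\lesssim\sqrt{d/t}\;H_{t(1+1/d)},\label{H2}\\
\|e\cdot\nabla H_t\|_1=|e|\,(\pi t)^{-1/2}\qquad(e\in\R^d).\label{H3}
\end{gather}
By \eqref{H3}, a vector field $V$ satisfies
\begin{equation}\label{H3b}
\|\dv H_tV\|_1\le(\pi t)^{-1/2}\|V\|_1,\qquad\Lip(H_tV)\le(\pi t)^{-1/2}\|V\|_\infty.
\end{equation}
If $\zeta$ is a standard Gaussian vector, then $\E\big||\zeta|-\sqrt d\big|\le d^{-1/2}\,\E\big||\zeta|^2-d\big|\le\sqrt2$. Since $|\nabla H_t|=\frac{|x|}{2t}H_t$, it follows that
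\begin{equation}\label{H4}
|\dv H_tV|\le\sqrt{d/t}\;H_t|V|+t^{-1/2}\|V\|_\infty.
\end{equation}
For $g\in L^1$, we integrate $\partial_\sigma H_\sigma g=\dv H_{\sigma-s/2}\nabla H_{s/2}g$ in $\sigma$ and use \eqref{H3b} and \eqref{H2}. This gives
\begin{equation}\label{H5}
\Big\|\max_{s\le\sigma\le8s}|H_\sigma g|\Big\|_1\lesssim\|g\|_1+\sqrt s\,\|\nabla H_{s/2}g\|_1\lesssim\sqrt d\,\|g\|_1.
\end{equation}
Finally, let $\nu=F/|F|$ where $F\ne0$. There $|F|^2|\partial_j\nu|^2=|\partial_jF|^2-(\nu\cdot\partial_jF)^2$. From $\partial_tF=\Delta F$ and an integration by parts,
$$-\frac{\d}{\d t}\int\Big(\sqrt{|F|^2+\varepsilon^2}-\varepsilon\Big)\ge\int_{\{F\ne0\}}\frac{|F|^2|D\nu|^2}{\sqrt{|F|^2+\varepsilon^2}}.$$
Integrating in time and letting $\varepsilon\to0$, we obtain
\begin{equation}\label{H6}
\int_s^t\!\!\int_{\{F\ne0\}}|F|\,|D\nu|^2\le\|\delta(s,t)\|_1.
\end{equation}

\subsection{Proof of Proposition \ref{Pheat}}
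We assume that $h=0$ until Step 5.

\subsubsection*{Step 1: Directions and cuts}
Apply Lemma \ref{Ldir} with $N=q+m$ and $A_k=\R^d$. Put
$$T_k=t_{k+m},\qquad\tau_k=\frac{T_k}{200d}\ge8d^2t_k,\qquad X_k=H_{T_k-\tau_k}Y_{k+m}=\sum_{i\ge k+m}H_{t_i-\tau_k}Z_i.$$
For $t\ge t_i/4$ consider the kernel $J_i(t)=\partial_tH_t+\frac{4d}{t_i}H_t$. Since $\partial_tH_t\ge-\frac{2d}{t_i}H_t$ in this range, we have
$$J_i(t)\ge\max\Big\{|\partial_tH_t|,\,\frac{2d}{t_i}H_t\Big\},\qquad\int J_i(t)=\frac{4d}{t_i},\qquad H_\sigma*J_i(t)=J_i(t+\sigma).$$
For $|\sigma|\le\tau_k/4$ define
$$R_k^\sigma=\sum_{i\ge k+m}\int_{\tau_k/2}^{2\tau_k}J_i(t_i-\tau+\sigma)*\chi_{B_i}\,\d\tau,$$
and note that $0\le R_k^\sigma\lesssim1$. We have
$$X_k-X_{k+1}=H_{T_k-\tau_k}Z_{k+m}+\sum_{i>k+m}\big(H_{t_i-\tau_k}-H_{t_i-2\tau_k}\big)Z_i.$$
The sum is controlled through $|\partial_tH_t|\le J_i(t)$. For the first term, \eqref{H1} gives $H_{T_k-\tau_k}\lesssim\tau_kJ_{k+m}(T_k-\tau)$ when $\tau_k/2\le\tau\le\tau_k$. Thus $4|X_k-X_{k+1}|\le c_1R_k^0$ with $c_1$ absolute, and we may apply Lemma \ref{Lcut} with $r_k=\min\{1,c_1R_k^0\}$ for $p<k<q$.

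By \eqref{H2} we have $|\dv X_k|\lesssim\sqrt{d/T_k}\le(d\,t_k)^{-1/2}$. Writing $R_k^0=H_{\tau_k/8}R_k^{-\tau_k/8}$ and using \eqref{H2} again, we get
\begin{equation}\label{cutgrad}
r_k|\dv X_k|+|\nabla r_k|\lesssim(d\,t_k)^{-1/2}\big(R_k^0+R_k^{\tau_k/(8d)}\big)\qquad(p<k<q).
\end{equation}
For $k=q$ the left-hand side is $\lesssim(d\,t_q)^{-1/2}$.

\subsubsection*{Step 2: The terms $[II]$ and $[III]$}
We claim that, for each integer $n\ge0$,
\begin{equation}\label{key}
\sum_k\ \sup\Big\{\int R_k^\sigma\,|F(s)|\ :\ |\sigma|\le\tau_k/4,\ \ t_{k-n}\le s\le t_k\Big\}\lesssim m+n.
\end{equation}
For $i\ge k+m$ let $K_{ik}=\int_{\tau_k/8}^{4\tau_k}J_i(t_{i-1}-\tau)\,\d\tau\ge0$. Then $\|K_{ik}\|_1\lesssim2^{k+m-i}$. By the fundamental theorem of calculus and \eqref{H1},
$$\sum_{k\le i-m}K_{ik}\le5\int_0^{t_i/(50d)}J_i(t_{i-1}-\tau)\,\d\tau\lesssim H_{t_{i-1}}.$$
For $\sigma$ and $s$ as in \eqref{key} and $\tau\in[\tau_k/2,2\tau_k]$, we have $\tau-\sigma-s\in[\tau_k/8,4\tau_k]$ and
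$$J_i(t_i-\tau+\sigma)*|F(s)|=J_i(t_{i-1}-\tau+\sigma+s)*\big(|F_{i-1}|+\delta(s,t_{i-1})\big).$$
Hence
$$\int R_k^\sigma\,|F(s)|\le\sum_{i\ge k+m}\int_{B_i}K_{ik}*\big(|F_{i-1}|+\delta(t_{k-n},t_{i-1})\big).$$
The left-hand side of \eqref{key} is therefore
$$\lesssim\sum_i\int_{B_i}H_{t_{i-1}}|F_{i-1}|+\sum_{l\ge0}2^{-l}\sum_k\|\delta(t_{k-n},t_{k+m+l-1})\|_1,$$
and the claim follows from Lemma \ref{Ldir}(ii) and \eqref{tel}.

Taking $n=0$ gives $[II]\lesssim m$. For $[III]$ we use $\omega_k\le\sum_{n\ge0}\int_{I_{k-n}}|\partial_tu(\cdot,s)|\,\d s$. By \eqref{H2}, for $s\le t_k$,
$$|\partial_tu(\cdot,s)|=|\dv H_{s/2}F(s/2)|\lesssim\sqrt{d/s}\;H_{s'}|F(s/2)|,\qquad s'=\tfrac s2\big(1+\tfrac1d\big)\le\tfrac{\tau_k}8.$$
In particular $\|\omega_q\|_1\lesssim\sqrt{d\,t_q}$, so the index $k=q$ contributes $O(1)$. For the other indices we use \eqref{cutgrad}, the identity $H_{s'}R_k^\sigma=R_k^{\sigma+s'}$ and \eqref{key}. The result is
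$$[III]\lesssim1+\sum_{n\ge0}2^{-n/2}(m+n+2)\lesssim m.$$

\subsubsection*{Step 3: Reduction of the term $[I]$}
We estimate $[I]$ with each $\mathcal C_k$ replaced by $\R^d$, and call the $k$-th summand $[I]_k$. By \eqref{H6} we can choose $s=s_k\in I_{k-2}$ such that $G=G_k=F(s)$ and $\nu=G/|G|$ satisfy
\begin{equation}\label{goods}
s\int_{\{G\ne0\}}|G|\,|D\nu|^2\le2\|\delta(t_{k-3},t_{k-2})\|_1.
\end{equation}
We drop the index $k$ from $X_k$, $T_k$ and $\tau_k$. For $t\in I_k$ we have $t-s\in[s,8s]$, and by Jensen's inequality
$$\psi_{1/2}\big(X(x),\nabla u(x,t)\big)\le\int H_{t-s}(x-y)\,\psi_{1/2}\big(X(x),G(y)\big)\,\d y.$$
If $|x-y|\le\sqrt T/10$, then $|X(x)-X(y)|\le\frac1{10}$ by \eqref{H3b}, so $\psi_{1/2}(X(x),G(y))\le\psi_{3/5}(X(y),G(y))$. Otherwise $|x-y|^2>2d\tau$, so $H_{t-s}(x-y)\le H_{\tau-s}(x-y)$. Convexity in the first variable and Lemma \ref{Ldir}(iii) give
\begin{align*}
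\iint H_{\tau-s}(x-y)\,\psi_{1/2}\big(X(x),G(y)\big)\,\d x\,\d y
&\le\iint H_{T-s}(z-y)\,\psi_{1/2}\big(Y_{k+m}(z),G(y)\big)\,\d z\,\d y\\
&\le2\|\delta(s,T)\|_1.
\end{align*}
Consequently,
\begin{equation}\label{Ik}
[I]_k\le\Big\|\max_{s\le\sigma\le8s}H_\sigma\,\psi_{3/5}(X,G)\Big\|_1+2\|\delta(s,T)\|_1.
\end{equation}
Let $E=E_k=\{X\cdot G<\frac45|G|\}$. Since $H_{T-\tau}\lesssim H_{T-s}$ by \eqref{H1}, the same convexity argument shows that
\begin{equation}\label{badmass}
\int_E|G|\le10\int\psi_{9/10}(X,G)\lesssim\|\delta(s,T)\|_1,\qquad\text{and so}\qquad\sum_k\int_{E_k}|G_k|\lesssim m.
\end{equation}
At this point the second bound in \eqref{H5} would give $[I]\lesssim m\sqrt d$. The next step removes the factor $m$.

\subsubsection*{Step 4: Using that $G$ is a gradient}
We bring in the direction field without delay,
$$W=H_{t_k-s}Y_k=\sum_{i\ge k}H_{t_i-s}Z_i.$$
It satisfies $|W|\le1$ and $\Lip(W)\lesssim s^{-1/2}$. By convexity and Lemma \ref{Ldir}(iii),
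\begin{equation}\label{Wgood}
\|\psi_{1/2}(W,G)\|_1\le2\|\delta(t_{k-3},t_k)\|_1.
\end{equation}
Fix a smooth $\eta:\R\to[0,1]$ with $\eta=1$ on $(-\infty,\frac35]$ and $\eta=0$ on $[\frac45,\infty)$. Let $\gamma=\eta(X\cdot\nu)$ and $\Gamma=\gamma G$, with $\Gamma=0$ where $G=0$. The field $\Gamma$ is Lipschitz and $|\Gamma|\le|G|\chi_E$. Put $g=W\cdot\Gamma$. From $|G|\le2W\cdot G+2\psi_{1/2}(W,G)$ we get
$$\psi_{3/5}(X,G)\le2|\Gamma|\le4g+4\psi_{1/2}(W,G).$$
Insert this in \eqref{Ik}. We apply the first bound in \eqref{H5} to $g$ and the second to $\psi_{1/2}(W,G)$. With \eqref{badmass} and \eqref{Wgood} this yields
\begin{equation}\label{Ik2}
[I]_k\lesssim\|\delta(s,T)\|_1+\sqrt d\,\|\delta(t_{k-3},t_k)\|_1+\sqrt s\,\|\nabla H_{s/2}\,g\|_1.
\end{equation}

Since $\partial_jG^l=\partial_lG^j$, where superscripts denote components, we have on $\{G\ne0\}$
\begin{equation}\label{curl}
\nabla g=\sum_l\partial_l(W^l\Gamma)-\Gamma\dv W+(DW)^{\mathsf T}\Gamma+(W\cdot G)\nabla\gamma-(W\cdot\nabla\gamma)G.
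\end{equation}
Almost everywhere on $\{G=0\}$, both $\nabla g$ and the sum over $l$ vanish. The heat evolution of that sum at time $s/2$ is
$$x\mapsto\int\big(W(y)\cdot\nabla H_{s/2}(x-y)\big)\,\Gamma(y)\,\d y,$$
whose $L^1$-norm is $\lesssim s^{-1/2}\|\Gamma\|_1$ by \eqref{H3}. For the other terms in \eqref{curl} we use
$$|(DW)^{\mathsf T}\Gamma|\le\Lip(W)|\Gamma|,\qquad|\nabla\gamma|\lesssim\big(\Lip(X)+|D\nu|\big)\chi_E.$$
Since $\sqrt s\,|D\nu|\le1+s|D\nu|^2$, we arrive at
$$\sqrt s\,\|\nabla H_{s/2}\,g\|_1\lesssim\int_E|G|\,\big(1+s|D\nu|^2+\sqrt s\,|\dv W|\big).$$
By \eqref{H4},
$$\sqrt s\,|\dv W|\lesssim1+\sqrt d\,\sum_{i\ge k}2^{(k-i)/2}H_{t_i-s}\chi_{B_i}.$$
Together with \eqref{goods}, this gives
$$\sqrt s\,\|\nabla H_{s/2}\,g\|_1\lesssim\int_E|G|+\|\delta(t_{k-3},t_{k-2})\|_1+\sqrt d\,\sum_{i\ge k}2^{(k-i)/2}\int_{B_i}H_{t_i-t_{k-3}}|F_{k-3}|.$$
We now sum \eqref{Ik2} over $k$. By \eqref{tel}, \eqref{badmass} and Lemma \ref{Ldir}(ii),
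$$[I]\lesssim m+\sqrt d+\sqrt d\,\sum_{n\ge0}2^{-n/2}(203+n)\lesssim\sqrt d.$$

\subsubsection*{Step 5: The perturbation}
For general $h$, apply Lemma \ref{Lcut} to $v=u+h$ with the same $X_k$ and $r_k$. Recall that $[I]$ was estimated over all of $\R^d$. The bounds for $[I]$ and $[II]$ thus increase by $O\big(\sum_k\|h_k\|_1\big)$. The function $\omega_k$ increases by at most $2\sum_{p<j\le k}t_j^{1/2}h_j$, and $r_k|\dv X_k|+|\nabla r_k|\lesssim t_k^{-1/2}$ by Step 1. So $[III]$ also increases by $O\big(\sum_j\|h_j\|_1\big)$.\qed

\section{Proof of Theorem \ref{Thm1}: conclusion}

\subsection{The third kernel}\label{Third}
Let $\varphi=\varphi_{1,1}$. For Lipschitz $g_1,g_2$ we have $|\nabla\max\{g_1,g_2\}|\le|\nabla g_1|+|\nabla g_2|$ almost everywhere. We may therefore split the time interval in \eqref{band} at $1$ and at the power of two in $[d,2d)$. Proposition \ref{Pell} covers $t\le1$.

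For $t\ge1$, substitute $s=\lambda t$ in \eqref{sub}:
$$\varphi_t=\int_0^\infty H_{\lambda t}\,\varrho_t(\lambda)\,\d\lambda,\qquad\varrho_t(\lambda)=\sqrt{\frac t{4\pi}}\,\lambda^{-3/2}e^{-t\ell^2/4},\qquad\ell=|\lambda^{1/2}-\lambda^{-1/2}|.$$
Differentiating $\int\varrho_t=1$ in $t$ shows that
\begin{equation}\label{mom}
\int\ell^2\varrho_t\,\d\lambda=2/t,\qquad\text{and hence}\qquad\int\ell\,\varrho_t\,\d\lambda\le\sqrt{2/t}.
\end{equation}
At $s=\lambda t$ we have $\partial_t\log\mu_t(s)=\frac1t+\frac12(1-\frac1\lambda)$, and $|1-\frac1\lambda|\le\ell+\ell^2$. Thus $\|\partial_t\varphi_t\|_1\lesssim t^{-1/2}$ for $t\ge1$, and
$$\Big\|\max_{1\le t\le2d}|F(t)|\Big\|_1\le1+\int_1^{2d}\|\partial_t\varphi_t\|_1\,\d t\lesssim\sqrt d.$$
This settles the middle range.

For $t\ge d$ we apply Proposition \ref{Pheat} with $h(\cdot,t)=(\varphi_t-H_t)*f$. For any $T>0$, \eqref{H2} and \eqref{H3b} give $\|\nabla H_{T/2}\|_1\lesssim\sqrt{d/T}$ and $\|\Delta H_{T/2}\|_1\lesssim\sqrt d/T$. Using \eqref{H5} with $s=T/2$, for the functions $|\nabla H_{T/2}|$ and $|\Delta H_{T/2}|$, we get
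$$\Big\|\max_{T\le t\le2T}t\,|\nabla H_t|\Big\|_1\lesssim d\sqrt T,\qquad\Big\|\max_{T\le t\le2T}t\,|\Delta H_t|\Big\|_1\lesssim d.$$
Now $H_{\lambda t}-H_t=\int_1^\lambda\theta t\,\Delta H_{\theta t}\,\frac{\d\theta}\theta$ and $|\Delta H_{\theta t}f|\le|\nabla H_{\theta t}|*|\nabla f|$. It follows that
$$\Big\|\max_{t\in I_k}\Big(|(H_{\lambda t}-H_t)\nabla f|+t_k^{-1/2}|(H_{\lambda t}-H_t)f|\Big)\Big\|_1\lesssim d\big(|\log\lambda|+|\sqrt\lambda-1|\big)\le2d\,\ell.$$
For $t\in I_k$ we have $\varrho_t\le\sqrt2\,\varrho_{t_{k-1}}$, so \eqref{mom} gives $\|h_k\|_1\lesssim d\,t_k^{-1/2}$. The sum of these bounds over $t_k\ge d$ is $\lesssim\sqrt d$. Inequality \eqref{band} is now proved for all three kernels.

\subsection{General data}\label{General}
Let $u_0\in L^1$ have bounded variation. Put $f=|u_0|$, so that $\Var(f)\le\Var(u_0)$, and let $u(\cdot,t)=S_tf$. The functions
$$U_n=\max_{t_{-n}\le t\le t_n}u(\cdot,t)$$
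are Lipschitz and integrable, and they increase pointwise to $u^*$. Approximate $f$ in $L^1$ by functions in $C_c^\infty$ whose variations tend to $\Var(f)$. For fixed $n$ the corresponding maxima converge uniformly to $U_n$. By \eqref{band} and lower semicontinuity, $\|\nabla U_n\|_1\lesssim\Lambda_d\Var(f)$.

Fix a coordinate direction $e_j$ and consider the lines $L$ parallel to it, parametrized by $\R^{d-1}$. On almost every $L$, both $\sup_Lu^*$ and the pointwise variation of $u^*|_L$ are at most $\liminf_n\int_L|\partial_jU_n|$. By Fatou's lemma, both are dominated by a function of $L$ with integral $\lesssim\Lambda_d\Var(f)$. In particular,
\begin{equation}\label{lines}
\int\sup_Lu^*\,\d L\lesssim\Lambda_d\Var(u_0).
\end{equation}
Thus $u^*\in L^1_{\rm loc}$ and $U_n\to u^*$ in $L^1_{\rm loc}$, whence $\Var(u^*)\lesssim\Lambda_d\Var(u_0)$.

Suppose now that $u_0\in W^{1,1}$. It remains to prove weak differentiability, for which we use the Banach--Zarecki theorem as in \cite{AP}. Choose nonnegative $f_l\in C_c^\infty$ with $\sum_l\|f-f_l\|_{W^{1,1}}<\infty$. By \eqref{lines} applied to $f-f_l$, for almost every $L$ we have $S_tf_l(x)\to u(x,t)$ uniformly on $L\times(0,\infty)$. We may also assume that $f_l|_L$ converges in $W^{1,1}(L)$.

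On such a line, $u^*$ is the uniform limit of the Lipschitz functions $f_l^*$, so it is continuous. Moreover $u(x,0^+)=\lim_lf_l(x)$ exists at every $x\in L$ and is absolutely continuous on $L$. Since $u\ge0$ and $u(x,t)\to0$ as $t\to\infty$, each value $u^*(x)$ equals $u(x,0^+)$ or one of the $U_n(x)$. Hence $u^*|_L$ maps null sets to null sets.

By the Banach--Zarecki theorem, a continuous function of bounded variation with this property is absolutely continuous on compact intervals. So $u^*$ is locally absolutely continuous on almost every line parallel to a coordinate axis, with integrable partial derivatives. It is therefore weakly differentiable, and $\|\nabla u^*\|_1=\Var(u^*)$. The proof of Theorem \ref{Thm1} is complete.\qed

\section{Proof of Theorem \ref{Thm2}}

Let $\mathbb B$ be the unit ball and let $u_0=\min\{1,|x|^{-2d}\}\ge\chi_{\mathbb B}$. Then $\|\nabla u_0\|_1\le2d\,|\mathbb B|$. The function $u^*\ge u_0$ is radial and Lipschitz, and it tends to zero at infinity. From $u^*(r)\le\int_r^\infty|(u^*)'|$ and Fubini's theorem, as in \cite[Section 2]{CGR},
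\begin{equation}\label{Hardy}
\|\nabla u^*\|_1\ge(d-1)\int\frac{u^*(x)}{|x|}\,\d x.
\end{equation}
For $d\ge2$ this is an equality when $u^*$ is replaced by $u_0$, so $\|\nabla u^*\|_1\ge\|\nabla u_0\|_1$. The same holds for $d=1$, because $u^*(0)=1$. We may thus assume that $d$ is large.

Suppose that $\{|x|\le2\}$ contains $n$ disjoint sets, each of which carries a fixed proportion of the mass of $S_t\chi_{\mathbb B}$ for some $t$. Then \eqref{Hardy} gives $\|\nabla u^*\|_1\gtrsim n\,d\,|\mathbb B|\gtrsim n\|\nabla u_0\|_1$. It remains to find $n\gtrsim\Lambda_d$ such sets.

Let $y$ be uniformly distributed in $\mathbb B$ and let $\zeta$ be an independent standard Gaussian vector. For $d^{-2}\le s\le d^{-1}$,
$$\E\Big||y+\sqrt{2s}\,\zeta|^2-1-2ds\Big|\le\frac2{d+2}+2\sqrt{2s}+2s\sqrt{2d}\le8\sqrt s.$$
By Markov's inequality, at least half of the mass of $H_s\chi_{\mathbb B}$ lies in the shell
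$$\mathcal S_s=\big\{x:\ \big||x|^2-1-2ds\big|\le16\sqrt s\big\}\subset\{|x|\le2\}.$$

\subsection{The heat kernel}
Take $s_j=17j\,d^{-3/2}$ for $1\le j\le\sqrt d/17$. The numbers $2ds_j$ are $34/\sqrt d$ apart, while $16\sqrt{s_j}\le16/\sqrt d$. The shells $\mathcal S_{s_j}$ are thus disjoint, and there are $\gtrsim\sqrt d$ of them.

\subsection{The Poisson kernel}
Let $t=4^j/d$, where $j\ge2$ and $2\cdot16^j\le d$. For $s\in[t^2,2t^2]$ we have $16\sqrt s\le ds$, and so
$$\mathcal S_s\subset\{x:\ dt^2\le|x|^2-1\le6dt^2\}.$$
In \eqref{sub} with $b=0$, the number $\int_{t^2}^{2t^2}\mu_t(s)\,\d s$ is a positive absolute constant. The set on the right therefore carries a fixed proportion of the mass of $S_t\chi_{\mathbb B}$. These sets are disjoint and lie in $\{|x|\le2\}$, and there are $\gtrsim\log d$ of them.

\subsection{The third kernel}
Use the datum $u_0(\cdot/R)$, and dilate both it and its maximal function back by the factor $R$. This leaves the ratio of the two gradient norms unchanged. In the notation of \S\ref{Third}, the rescaled maximal function dominates
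$$\int_0^\infty H_{\lambda s_j}\chi_{\mathbb B}\ \varrho_{R^2s_j}(\lambda)\,\d\lambda.$$
By \eqref{mom}, this tends to $H_{s_j}\chi_{\mathbb B}$ in $L^1$ as $R\to\infty$. For large $R$, the shells used for the heat kernel again give the lower bound $c\sqrt d$.\qed

\end{document}
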